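\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Isom}{\operatorname{Isom}}

\begin{document}

\title{A Hasse--Herbrand inequality for \'etale cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

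\begin{abstract}
Let $K$ be a complete discrete valuation field of residue characteristic $p>0$, and let $X$ be a normal model of a smooth variety over $K$. The singularities of $X$ are arbitrary, and the residue field may be imperfect.

We extend to $X$ the bound that Herbrand's theorem gives for induced representations. If a lisse sheaf of order prime to $p$ has conductor at most $t$ at the generic points of the special fiber, then the wild breaks of its nearby cycles are at most $\delta+\max\{t,\min(\delta,e_K)/(p-1)\}$, where $\delta$ is the different of $X$. This bound is optimal. We also prove a logarithmic version and, in mixed characteristic, a bound $t+\delta+O(e_K(n+\log(i+1)))$ for $H^i$ of sheaves killed by $p^n$.
\end{abstract}

\section{Introduction}

Let $L/K$ be a finite separable extension of local fields. Herbrand's theorem
\[
G_K^u\cap G_L=G_L^{\psi_{L/K}(u)}
\]
describes how ramification changes when a representation is induced from $G_L$ to $G_K$. For large $u$ the function $\psi_{L/K}$ is affine, with constant term determined by the different. If everything is measured by the valuation of $K$, induction takes a large conductor $t$ to $t+\delta$, where $\delta$ is the valuation of the different.

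Leal \cite{L2} defined Hasse--Herbrand functions for extensions $M/K$ in which $M$ has imperfect residue field, and found that
\begin{equation}\label{eq:leal}
\psi^{\mathrm{ab}}_{M/K}(u)=e(M/K)u-\delta_\tor(M/K)\qquad(u\gg0).
\end{equation}
In \cite{L3} she showed that, in positive characteristic, these functions are convex and piecewise linear. The basic examples of such $M$ are the local fields at the generic points of the special fiber of a model $X$ over $\OO_K$. Since induction is the cohomology of a variety of dimension zero, one can ask whether the different also controls the ramification of the cohomology of $X$.

Earlier results concern either dimension zero or models with no logarithmic different. In dimension zero there is Fontaine's bound for finite flat group schemes \cite{Fo}. For log smooth models, the nearby cycles of a constant sheaf of order prime to $p$ are tame \cite{RZ,Na}. For semistable models, Leal \cite{L1} conjectured that taking cohomology does not increase the logarithmic conductor of an $\ell$-adic sheaf. She proved this in rank one and relative dimension one, and Hu--Teyssier \cite{HT} and Hu \cite{Hu} treated higher ranks and dimensions. These three papers assume that $K$ has characteristic $p$. For $p$-torsion coefficients, the bounds of \cite{Ha,CL,Co} apply to constant sheaves under good or semistable reduction.

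Here we treat arbitrary normal models and wildly ramified sheaves of any rank. We consider pairs $(X,H)$, where $X$ is a flat $\OO_K$-scheme of finite type with smooth generic fiber and $H$ is a divisor, possibly empty, with normal crossings on the generic fiber. Let $j:U\to X_K$ be the complement of $H$. The pair has a \emph{different} $\delta(X,H)\in\Z_{\geq0}$ (Definition \ref{def:different}). For a hypersurface with $H$ empty, it is the least $d$ such that $\pi^d$ lies in the Jacobian ideal. The \emph{conductor} of a sheaf on $U$ is computed only at the generic points of the special fiber (Definition \ref{def:conductor}). Put
\[
\varphi_\delta(t)=\delta+\max\left\{t,\ \frac{\min(\delta,e_K)}{p-1}\right\}.
\]
Our results are as follows.

\begin{theorem}\label{thm:main}
Let $(X,H)$ be a pair with different $\delta$. Let $\F$ be a lisse sheaf on $U$ of order prime to $p$, tame along $H_K$, with conductor at most $t$. Then $G_K^{(u)}$ acts trivially on all $R^i\Psi(j_!\F)$ for
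\[
u>\max\{1,\varphi_\delta(t)\}.
\]
If $X$ is proper, it also acts trivially on all $H^i_c(U_{\overline K},\F)$.
\end{theorem}

The bound is attained for every $\delta\geq1$ (\S\ref{ss:sharp}). If $K$ has characteristic zero, tameness along $H_K$ is automatic. Moreover every smooth variety is then the $U$ of a normal proper pair: take a model of a normal crossings compactification, blow up the closures of the boundary components, and normalize. So in this case the theorem covers all lisse sheaves of order prime to $p$ on all smooth varieties.

For a regular model with a normal crossings divisor $D$, we define in \S\ref{ss:log} an invariant $\delta_\tor(X,D)$ that globalizes $\delta_\tor(M/K)/e(M/K)$. The next theorem is the cohomological counterpart of \eqref{eq:leal}.

\begin{theorem}\label{thm:log}
Assume that the residue field of $K$ is perfect. Let $X$ be regular, flat and of finite type over $\OO_K$, and let $D$ be a strict normal crossings divisor containing the reduced special fiber, such that $X_K$ is smooth and $D_K$ has normal crossings over $K$. Let $\F$ be a lisse sheaf on $U=X\setminus D$ of order prime to $p$, tame along $D_K$, with logarithmic conductor at most $t$. Then $G_K^u$ acts trivially on all $R^i\Psi(j_!\F)$, and on all $H^i_c(U_{\overline K},\F)$ if $X$ is proper, for
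\[
u>\varphi_{\delta_\tor(X,D)}(t).
\]
\end{theorem}

A semistable pair has $\delta_\tor=0$, and this special case is Leal's conjecture.

\begin{theorem}\label{thm:p}
Assume that $K$ has characteristic zero. Let $X$ be flat and projective over $\OO_K$, with smooth generic fiber and different $\delta$. Let $\F$ be a lisse sheaf on $X_K$, killed by $p^n$, with conductor at most $t$. Then $G_K^{(u)}$ acts trivially on $H^i(X_{\overline K},\F)$ for
\[
u>t+\delta+\frac{pe_K}{p-1}\left(n+2\sum_{q=1}^i\frac1q\right).
\]
\end{theorem}

The coefficients of $t$ and $\delta$ in Theorem \ref{thm:p} cannot be lowered. We make no such claim for the last term.

The proofs rest on the construction of a homotopy. An element $\sigma$ of a higher ramification group is joined to the identity by a disc that parametrizes untilts, all congruent to one another modulo $\pi^r$. A point of $X$ can be moved along this disc, but it then satisfies the equations of $X$ only modulo $\pi^r$. A sharp form of Hensel's lemma returns it to $X$ with a loss of precision $\delta$. If $r-\delta>t$, the sheaf is constant along the resulting path.

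Several ingredients come from earlier work. The link between ramification and approximate solutions is due to Fontaine \cite{Fo} and Abbes--Saito \cite{AS}, and the distance between untilts to Fargues--Fontaine \cite{FF}. Our different comes from the ideals of Elkik \cite{El} and Gabber--Ramero \cite[\S5.4]{GR}. The lifting lemma extends Fontaine's divided power argument, and is modeled on the construction of tubular neighborhoods from Euler-like vector fields \cite{BLM}. A related phenomenon, that the mod $p$ cohomology of the generic fiber of a smooth formal scheme depends only on a truncation, was found by Hahn--Levy--Senger \cite{HLS} by other methods.

\begin{notation}
The field $K$ is complete for a discrete valuation $v$, with $v(\pi)=1$ for a prime element $\pi$. Its residue field $k$ has characteristic $p>0$. We put $e_K=v(p)$, which may be infinite, and $e'=pe_K/(p-1)$. The completion of a separable closure $\overline K$ is $C$.

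For a complete discrete valuation field $M$, we write $G_M^{(u)}$ and $G^u_{M,\log}$ for the non-logarithmic and logarithmic ramification groups of \cite{AS}. If the residue field is perfect, $G_M^u$ is the classical upper numbering. Indices are rational.

A lisse sheaf is a locally constant \'etale sheaf of finite abelian groups. The theorems pass to $\ell$-adic sheaves, $\ell\ne p$, by taking limits. We write $\widehat X_L$ for the rigid generic fiber over $L$ of the formal completion of $X$. For a perfectoid pair $(R,R^+)$ over $K$ and a rational number $r$, we write $\pi^rR^+$ for the set of $f\in R$ with $|f|\leq|\pi|^r$ everywhere.
\end{notation}

\section{Definitions and previous results}

\subsection{Ramification groups}

We use the following facts.
\begin{enumerate}[(R1)]
\item For $u>1$ the group $G_M^{(u)}$ is pro-$p$, and it equals $G_M^{u-1}$ if the residue field is perfect \cite[Proposition 3.7]{AS}. Let $k$ be algebraically closed, let $L/K$ be finite Galois, and put $i(\gamma)=v(\gamma\pi_L-\pi_L)$. Then $\sigma\in G(L/K)^{(u)}$ if and only if $\sum_{\gamma}\min\{i(\gamma),i(\sigma)\}\geq u$ \cite[\S1]{Fo}.

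\item Let $M'/M$ be finite separable, with $\OO_{M'}=\OO_M[T_1,\dots,T_m]/(f_1,\dots,f_l)$. Let $\mathcal U$ be the affinoid over $M$ defined by $v_M(T_j)\geq0$ and $v_M(f_j)\geq c$. By the definition in \cite[\S3]{AS}, the group $G_M^{(c)}$ fixes all embeddings of $M'$ if and only if each geometric component of $\mathcal U$ contains exactly one zero of $(f_1,\dots,f_l)$. In that case the inclusion $\Spa M'\to\mathcal U$ has a retraction over $M$.

\item We have $G_M^{(c+1)}\subset G^c_{M,\log}$. If $M'/M$ is tame with ramification index $N$, then $G^{Nc}_{M',\log}=G^c_{M,\log}$ for $c>0$ \cite[Proposition 3.15]{AS}.

\item There is a complete extension $K'/K$, with $e(K'/K)=1$ and algebraically closed residue field, such that $G_{K'}^{(u)}\to G_K^{(u)}$ is surjective for all $u>1$. This follows from \cite[Theorem 2.3 and Proposition 2.5]{Sa}.
\end{enumerate}

\subsection{The different and the conductor}

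A \emph{pair} $(X,H)$ consists of a flat $\OO_K$-scheme $X$ of finite type and effective Cartier divisors $H_1,\dots,H_b$, with $b\geq0$, such that $X_K$ is smooth and the $(H_j)_K$ are smooth and cross normally over $K$. A \emph{presentation} of an affine open $\Spec A\subset X$ is an isomorphism $A=P/I$, where $P$ is smooth over $\OO_K[y_1,\dots,y_b]$ and $y_j$ maps to an equation of $H_j$.

\begin{definition}\label{def:different}
An \emph{Euler derivation of level $d$} is an $\OO_K$-linear derivation $\partial:P\to I$ such that
\[
\partial g\equiv\pi^dg\pmod{I^2}\quad(g\in I),\qquad \partial y_j\in y_jI\quad(j\leq b).
\]
The \emph{different} $\delta(X,H)$ is the least integer $d\geq0$ such that $X$ is covered by presentations with an Euler derivation of level $d$. If $b=0$ we write $\delta(X)$.
\end{definition}

\begin{lemma}\label{lem:different}
\begin{enumerate}[(i)]
\item The existence of an Euler derivation of level $d$ depends only on $A$ and the equations of the $H_j$. If $b=0$, it means that $\pi^d$ kills $\Ext^1_A(L_{A/\OO_K},-)$, which is a local condition on $\Spec A$.
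\item If $I$ is generated by a nonzerodivisor $g$, it means that $\pi^d$ lies in the ideal of $A$ generated by the $\theta(g)$, where $\theta$ runs over the vector fields on $\Spec P$ that are logarithmic along $y_1\cdots y_b=0$.
\item The different is finite. It does not increase under \'etale morphisms, or under extensions of $K$ with ramification index $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega_P(\log)$ be the projective module of differentials over $\OO_K$ with logarithmic poles along the $y_j$. For an $A$-module $N$, put
\[
T(N)=\operatorname{coker}\bigl(\Hom_P(\Omega_P(\log),N)\to\Hom_A(I/I^2,N)\bigr).
\]
By projectivity, an Euler derivation of level $d$ exists if and only if $\pi^d$ kills the class of the identity in $T(I/I^2)$. This is a local condition, and it holds if and only if $\pi^d$ kills every $T(N)$.

Up to homotopy, the complex $I/I^2\to\Omega_P(\log)\otimes A$ does not depend on $P$. As for the naive cotangent complex, one compares two presentations with their tensor product over $\OO_K[y_1,\dots,y_b]$. This gives (i), and (ii) is immediate from the description by $T$.

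The differential of this complex becomes split injective after inverting $\pi$, so the different is finite. An \'etale $A$-algebra lifts locally to an \'etale $P$-algebra, to which $\partial$ extends. It also extends after base change.
\end{proof}

\begin{definition}\label{def:conductor}
Let $(X,H)$ be a pair with $X$ normal, and let $t\geq0$. A lisse sheaf or finite torsor on $U$ has \emph{conductor at most $t$} if $G_M^{(c)}$ acts trivially on it for all $c>t\,e(M/K)$. Here $M$ runs over the fraction fields of the completed local rings of $X$ at the generic points of the special fiber. The \emph{logarithmic conductor} is defined in the same way with $G^c_{M,\log}$.

By convention, a constant sheaf has conductor $0$ even when $X$ is not normal.
\end{definition}

\subsection{Untilts and diamonds}

Assume that $k$ is algebraically closed. For a finite extension $L/K$ and a perfectoid pair $(R,R^+)$ over $k$, let $W_L(R^+)$ be the $\pi$-adic completion of $\OO_L\otimes_{W(k)}W(R^+)$. If $\tau$ is a topologically nilpotent unit of $R$, then $W_L(R^+)/(\pi_L-[\tau])$ is the ring of integral elements of an untilt of $R$ over $L$ \cite[\S II.1]{FS}. If $R$ is an algebra over $C^\flat$, its standard untilt $R^\sharp$ over $C$ is given by
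\[
R^{\sharp+}=W_K(R^+)/(\xi),\qquad \xi=\pi-[\pi^\flat].
\]
In characteristic $p$, an untilt over $L$ is just an $L$-algebra structure on $R$.

We regard analytic adic spaces as diamonds, and use the following results of \cite{Sc3}.
\begin{enumerate}[(D1)]
\item An analytic adic space over $\Z_p$ and its diamond have the same \'etale site (Lemma 15.6). Finite \'etale covers satisfy v-descent (Proposition 9.7).
\item \'Etale cohomology takes cofiltered limits of spatial diamonds to colimits (Proposition 14.9).
\item For a quasicompact quasiseparated morphism $f$ of locally spatial diamonds, $Rf_*$ commutes with quasi-pro-\'etale base change. On sheaves killed by an integer prime to $p$, it commutes with any base change (Corollary 16.10).
\item A quasicompact subsheaf of a spatial diamond is a spatial diamond (Proposition 11.20).
\end{enumerate}
We also use two comparison theorems, valid for all torsion coefficients. The stalks of nearby cycles are the colimits of the cohomology of the rigid generic fibers of affine \'etale neighborhoods \cite[Theorem 3.5.13]{Hub}. Proper direct images commute with analytification \cite[Theorem 3.7.2]{Hub}.

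\section{Fundamental lemmas}

In this section $k$ is algebraically closed. We construct the three pieces of the homotopy: the correction of approximate points, the disc of untilts, and the transport of torsors along that disc.

\subsection{Lifting approximate points}

The usual form of Hensel's lemma needs precision $r>2d$. The next lemma lowers this to $r>\varphi_d(0)$.

\begin{lemma}\label{lem:hensel}
Let $(R,R^+)$ be a perfectoid pair over $K$, and let $\Lambda$ be $\OO_K$ or $R^+$. Let $P$ be a $\pi$-torsion free $\Lambda$-algebra, $I$ an ideal, and $a\in\Lambda$ an element with $|a|=|\pi|^d$. Let $\partial:P\to I$ be a $\Lambda$-linear derivation with $\partial g\equiv ag\pmod{I^2}$ for $g\in I$. Let $z:P\to R^+$ be a $\Lambda$-algebra map with $z(I)\subset\pi^rR^+$. Assume one of the following:
\begin{enumerate}[(a)]
\item $r>d+e_K/(p-1)$;
\item $r>d+d/(p-1)$, and $P$ is a polynomial ring.
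\end{enumerate}
Then there is a $\Lambda$-algebra map $\rho(z):P/I\to R^+$, natural in $(R,R^+)$, with
\[
\rho(z)\equiv z\pmod{\pi^{r-d}},\qquad \rho(z)=z\ \text{ if }z(I)=0.
\]
In case (a), it depends only on $z$ and $\partial/a$, and is compatible with localization of $P$.

If $P$ is a polynomial ring and $\partial y\in yI$ for one of the variables $y$, then $\rho(z)(y)=\epsilon(z)z(y)$ for a natural unit $\epsilon(z)\in R^+$, equal to $1$ if $z(I)=0$.
\end{lemma}

\begin{proof}
Let $P'=P[I/a]\subset P[1/\pi]$, let $J$ be the ideal of $P'$ generated by $I/a$, and put $E=\partial/a$. The map $z$ extends to $P'$, and $z(J)\subset\pi^{r-d}R^+$. We have $E(P)\subset J$, and $E(g/a)\equiv g/a\pmod{J^2}$ for $g\in I$. Hence $E(P')\subset J$, and $E$ acts on $J^n/J^{n+1}$ as multiplication by $n$.

When $n!$ is nonzero in $K$, put
\[
\Pi_n=\sum_{l=0}^n(-1)^l\binom El=\prod_{l=1}^n\left(1-\frac El\right).
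\]
Then
\begin{equation}\label{eq:euler}
\binom EnP'\subset\frac{J^n}{n!},\qquad \Pi_nJ\subset\frac{J^{n+1}}{n!}.
\end{equation}
Vandermonde's identity gives
\begin{equation}\label{eq:leibniz}
\binom En(fg)=\sum_{l=0}^n\binom Elf\cdot\binom E{n-l}g.
\end{equation}

In case (a), we use $v(n!)\leq(n-1)e_K/(p-1)$ for $n\geq1$. By \eqref{eq:euler}, the limit $\rho(z)=\lim z\circ\Pi_n$ exists, kills $I$, and is congruent to $z$ modulo $\pi^{r-d}$. By \eqref{eq:leibniz} it is a ring homomorphism. The formula involves only $z$ and $E$.

In case (b), the same relations show that $\Pi_{p-1}:P\to P'/J^p$ is a ring homomorphism that kills $I$. Define $z_1:P\to R^+$ by $z_1(y)=z(\Pi_{p-1}y)$ for each variable $y$. Then
\[
z_1\equiv z\pmod{\pi^{r-d}},\qquad z_1(I)\subset\pi^{p(r-d)}R^+.
\]
Since $r>pd/(p-1)$, the iterates of $r\mapsto p(r-d)$ increase to infinity. Repeating the construction therefore gives a convergent sequence $z_n$, and we let $\rho(z)$ be its limit.

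Finally, suppose that $Ey=ye_0$ with $e_0\in J$. Then $\Pi_ny=y\,\Pi'_n(1)$, where $\Pi_n'$ is obtained by replacing $E$ with $E+e_0$. This operator also acts by $n$ on $J^n/J^{n+1}$, so it satisfies the same estimates. Thus $\epsilon(z)$ is obtained as a limit in $1+\pi^{r-d}R^+$ in both cases.
\end{proof}

\subsection{A disc of untilts}

Let $\D=\Spa C^\flat\langle\eta^{1/p^\infty}\rangle$ be the perfectoid closed unit disc. Products of spaces over $C^\flat$ are taken over $C^\flat$.

\begin{proposition}\label{prop:disc}
Let $L\subset C$ be a finite Galois extension of $K$. Let $u>1$, let $1\neq\sigma\in G(L/K)^{(u)}$, and let $0<r<u$ be rational. There are a point $\eta_\sigma\in C^\flat$ with $0<|\eta_\sigma|<1$, and an untilt $\D^\natural$ of $\D$ over $L$, with the following properties.
\begin{enumerate}[(i)]
\item For each affinoid perfectoid $\Spa(R,R^+)\to\D$, there is a natural $\OO_K$-algebra map
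\[
\kappa:R^{\sharp+}\to R^{\natural+}/\pi^r,\qquad f^\sharp\mapsto f^\natural\quad(f\in R^+).
\]
\item Over $\eta=0$ and over $\eta=\eta_\sigma$, the untilts $\natural$ and $\sharp$ coincide as untilts over $K$, and $\kappa$ is the reduction map. The resulting embeddings $L\to C$ are the inclusion and $\sigma$, respectively.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\mu(s)=\min_{l\geq0}(le_K+s/p^l)$, with $\mu(s)=s$ in characteristic $p$. This is an increasing bijection of $[0,\infty)$.

We first claim that every $w\in\OO_C^\times$ has the form $(w^\flat)^\sharp$ with
\begin{equation}\label{eq:root}
\mu(v(w^\flat-1))\geq v(w-1).
\end{equation}
This is clear in characteristic $p$. Otherwise put $w_0=w$, let $w_{l+1}$ be a $p$-th root of $w_l$ closest to $1$, and put $a_l=v(w_l-1)$. The Newton polygon of $(1+T)^p-w_l$ gives $a_{l+1}\geq\max\{a_l/p,\ a_l-e_K\}$. So $p^la_l$ increases to $v(w^\flat-1)$, which is therefore at least $p^l(a_0-le_K)$ for every $l$. This is \eqref{eq:root}.

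Put $\nu=v(\pi_L)$, and choose $\varpi\in C^\flat$ with $\varpi^\sharp=\pi_L$. By the claim, for $\gamma\in G(L/K)$ there are elements $\varpi_\gamma$, with $\varpi_1=\varpi$, such that
\[
\varpi_\gamma^\sharp=\gamma\pi_L,\qquad \nu+\mu(v(\varpi_\gamma/\varpi-1))\geq i(\gamma).
\]
By (R1) and $u>1$, we can choose a rational number $a$ with
\[
\nu<a<i(\sigma),\qquad \sum_\gamma\min\{i(\gamma),a\}\geq r.
\]
Choose $\beta\in C^\flat$ with $\nu+\mu(v(\beta))=a$, and define
\[
R^{\natural+}=W_L(R^+)/\bigl(\pi_L-[\varpi(1+\beta\eta)]\bigr),\qquad
\eta_\sigma=\beta^{-1}(\varpi_\sigma/\varpi-1).
\]
Since $a<i(\sigma)$, we have $|\eta_\sigma|<1$. At $\eta=0$ and $\eta=\eta_\sigma$, the relation reads $\pi_L=[\varpi_\gamma]$ with $\gamma=1$ and $\gamma=\sigma$. It is satisfied by the map $W_L(R^+)\to R^{\sharp+}$ that is standard on $W_K(R^+)$ and is $\gamma$ on $\OO_L$. This gives the identifications in (ii).

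It remains to show that $\xi$ maps into $\pi^rR^{\natural+}$. The map $W_K(R^+)\to R^{\natural+}/\pi^r$ then induces $\kappa$.

The polynomial $F(T)=\prod_\gamma(T-\gamma\pi_L)$ is Eisenstein over $\OO_K$, and
\[
\prod_\gamma(T-[\varpi_\gamma])-F(T)=\xi\,Q(T)
\]
for some $Q\in W_K(\OO_{C^\flat})[T]$. Put $T=0$ and map to $W_K(k)=\OO_K$. The left side and $\xi$ both become prime elements, so $Q(0)$ is a unit. Hence $Q(\pi_L)$ is a unit, and in $W_L(\OO_{C^\flat})$ we have
\begin{equation}\label{eq:factor}
\xi=Q(\pi_L)^{-1}\prod_\gamma(\pi_L-[\varpi_\gamma]).
\end{equation}

In $R^\natural$, the element $\varpi^\natural$ is $\pi_L$ times a unit of $R^{\natural+}$. So $|f^\natural|=|\pi|^{v(f)}$ for all $f\in C^\flat$. For $f\in R^+$ we have $[1+f]-1=\sum_lp^l[c_l]$ with $c_l\in f^{1/p^l}R^+$. Therefore
\[
\pi_L-\varpi^\natural\in\pi^aR^{\natural+},\qquad
\varpi_\gamma^\natural-\varpi^\natural\in\pi^{i(\gamma)}R^{\natural+}.
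\]
The factor of \eqref{eq:factor} indexed by $\gamma$ thus maps into $\pi^{\min\{i(\gamma),a\}}R^{\natural+}$. The choice of $a$ finishes the proof.
\end{proof}

We write $\D'$ for the subdisc $|\eta|\leq|\eta_\sigma|$.

\subsection{Transport of torsors}\label{ss:transport}

Let $A=\OO_K[y_1,\dots,y_N]/I$ and $X=\Spec A$. Let $B$ be the space over $C^\flat$ whose $(R,R^+)$-points are the pairs
\[
x:A\to R^{\sharp+},\qquad y^\flat\in(R^+)^N\ \text{ with }(y^\flat)^\sharp=x(y).
\]
It is the limit of the finite flat covers $B_l\to\widehat X_C$ obtained by adjoining $p^l$-th roots of all the $y_j$. Its untilt is Zariski closed in a perfectoid polydisc. So $B=\Spa(S,S^+)$ is affinoid perfectoid, and the functions coming from the $B_l$ are dense in $S^\sharp$ \cite[Lemma II.2.2]{Sc2}.

Call a geometric point $\Spa(\Omega,\OO_\Omega)\to B$ \emph{generic} if its center on $X$ is a generic point of the special fiber.

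\begin{lemma}\label{lem:boundary}
Assume that $A$ is flat and that $X_K$ is smooth of pure dimension $d$. Then the spectral norm of $S$ is the supremum of the absolute values at the generic points.
\end{lemma}

\begin{proof}
Lift a Noether normalization of $A/\pi$. This gives a finite map from $\widehat X_C$ to the unit polydisc of dimension $d$. It is flat, because both spaces are smooth of dimension $d$. Thus each $B_l$ is finite flat over the polydisc.

The maximum of a function on a fiber of this map is $\max_m|c_m|^{1/m}$, where the $c_m$ are the coefficients of its characteristic polynomial. It is therefore largest on the fiber over the Gauss point. The points of $B$ over the Gauss point are generic. The lemma follows from density and from $|f|=|f^\sharp|$.
\end{proof}

Base change can destroy normality, so we keep track of an original model. We consider the following situation.
\begin{itemize}
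\item[($*$)] The hypotheses of Lemma \ref{lem:boundary} hold. The field $K$ is an extension of a complete discrete valuation field $K_0$, with $e(K/K_0)=1$. There is a flat $\OO_{K_0}$-morphism from $X$ to a normal affine pair $(X_0,H_0)$. We are given a torsor $V$ under a finite group on the open set $U_0$ of that pair, with conductor at most $t$.
\end{itemize}
Fix the data of Proposition \ref{prop:disc}. Give $\D^m$ the untilt $\natural$ coming from its first factor, and put $o=(0,\dots,0)$ and $o_\sigma=(\eta_\sigma,0,\dots,0)$.

\begin{proposition}\label{prop:transport}
Assume $(*)$. Let $h:A\to\OO^{\natural+}(B\times\D^m)$ be an $\OO_K$-algebra map that equals $x$ over $o$ and $o_\sigma$. Assume that $h\equiv\kappa\circ x\pmod{\pi^{r'}}$ for some rational $r'$ with $t<r'\leq r$.

Let $W\to B\times\D^m$ be finite \'etale, with sections $w$ and $w_\sigma$ over $o$ and $o_\sigma$. Assume that, over each generic point of $B$, the cover $W$ is $\Isom(x^*V,h^*V)$ and both sections are the identity. Then $W$ has a section extending $w$ and $w_\sigma$ over the product of $B$ with the open unit polydisc.
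\end{proposition}

\begin{proof}
We first work over a generic point of $B$, with field $\Omega$. Write $\D^m_\Omega=\Spa(R,R^+)$. By flatness, the center on $X_0$ is a generic point of the special fiber. Let $M$ be its local field, so that $x$ induces a map $\OO_M\to\OO_{\Omega^\sharp}$. By the congruence, $h$ sends functions that are invertible at the center to units. So it induces a map $\OO_M\to R^{\natural+}$, which is still congruent to $\kappa\circ x$.

Let $M'/M$ be the Galois extension that splits $V$. Present $\OO_{M'}$ as in (R2), and take $c=r'e(M/K_0)$. Extend $x$ to $\tilde x:\OO_{M'}\to\OO_{\Omega^\sharp}$, and choose $T_j^\flat\in\OO_\Omega$ with $(T_j^\flat)^\sharp=\tilde x(T_j)$. Apply $\kappa$ to the equations satisfied by the $\tilde x(T_j)$. We find that the $(T_j^\flat)^\natural$ satisfy the equations of $\OO_{M'}$ modulo $\pi^{r'}$, with coefficients transported by $h$. They therefore define a morphism $(\D^m_\Omega)^\natural\to\mathcal U$ over $h$.

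Compose this morphism with the retraction in (R2). We obtain a lift of $h$ to $\Spa M'$ that equals $\tilde x$ at $o$ and at $o_\sigma$. Together with $\tilde x$, it gives a section of $W$ over $\D^m_\Omega$ through $w$ and $w_\sigma$.

We now apply the maximum principle. Write $\eta$ for the tuple of coordinates on $\D^m$. Completed perfection does not change the category of finite \'etale algebras \cite[Proposition 5.4.53]{GR}. So $W$ comes from a finite \'etale $S\langle\eta\rangle$-algebra $\mathcal A$. The section $w$ lifts uniquely to an algebra map
\[
\mathcal A\to S[[\eta]],\qquad f\mapsto\sum_\alpha f_\alpha\eta^\alpha.
\]
By uniqueness, its specialization at a generic point is the section constructed above, which takes values in $\Omega\langle\eta\rangle$.

Since $f$ is integral over $S\langle\eta\rangle$, the Gauss norm of its image in $\Omega\langle\eta\rangle$ is bounded independently of the generic point. By Lemma \ref{lem:boundary}, the $f_\alpha$ are bounded in $S$. So the series converge on the open polydisc and define a section there. Finally, $\sum f_\alpha o_\sigma^\alpha-w_\sigma(f)$ vanishes at every generic point, and hence is zero.
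\end{proof}

\section{Sheaves of order prime to $p$}

\subsection{Arbitrary models}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A pro-$p$ group that acts continuously and unipotently on a torsion group of exponent prime to $p$ acts trivially. So triviality of the action of $G_K^{(u)}$ passes from the terms of a spectral sequence to its abutment. In particular, the statement about $H^i_c$ follows from the statement about nearby cycles, which is local on $X$.

\emph{Step 1: reductions.} We may assume that $X$ is affine and connected, and has an Euler derivation $\partial$ of level $\delta$. Let $\Gamma$ be the monodromy group of $\F$, and $V$ the corresponding torsor. Nearby cycles commute with extension of the base trait \cite[Proposition 3.7]{De}. So by (R4) we may assume that $k$ is algebraically closed. From now on, we only retain that $X$ is flat over the original model.

Let $q'$ be the prime-to-$p$ part of $|\Gamma|$, and adjoin $q'$-th roots of $y_1,\dots,y_b$. Since $\partial y_j\in y_jI$, the derivation $\partial$ extends to an Euler derivation of level $\delta$ for the new pair. By the Hochschild--Serre spectral sequence, it suffices to treat that pair. The inertia groups of $V$ along $H_K$ then have order dividing a power $q$ of $p$. If $K$ has characteristic $p$, we can take $q=1$.

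Put $\G=j_!\F$. By the comparison theorem for nearby cycles and Lemma \ref{lem:different}, it suffices to prove that $G_K^{(u)}$ acts trivially on $H^i(\widehat X_C,\G)$ in the following situation:
\[
X=\Spec A,\qquad A=\OO_K[y_1,\dots,y_N]/I,
\]
there is an Euler derivation of level $\delta$, and either $\F$ is constant or $(*)$ holds.

Every class comes from some $\omega\in H^i(\widehat X_L,\G)$ with $L/K$ finite Galois. Let $1\neq\sigma\in G(L/K)^{(u)}$. We must show that the pullbacks $\omega_C$ and $\sigma\omega_C$ along the two embeddings $L\to C$ agree. Choose a rational $r$ with $\varphi_\delta(t)<r<u$, and apply Proposition \ref{prop:disc}.

\emph{Step 2: the homotopy.} On $B\times\D$, consider the point $z=(y^\flat)^\natural$ of affine space. For $g\in I$ we have
\[
g(z)\equiv\kappa\bigl(g(x(y))\bigr)=0\pmod{\pi^r}.
\]
Since $r>\varphi_\delta(0)$, one of the two cases of Lemma \ref{lem:hensel} applies. The point $\rho(z)$ defines a morphism of diamonds
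\[
h:B\times\D\to\widehat X_L,\qquad h\equiv\kappa\circ x\pmod{\pi^{r-\delta}}.
\]
At $\eta=0$ and $\eta=\eta_\sigma$ we have $z=x(y)$. So there $h$ is the projection to $\widehat X_C$, followed by the map to $\widehat X_L$ given by the inclusion and by $\sigma$, respectively.

\emph{Step 3: the coefficients.} We claim that on $B\times\D'$ there is an isomorphism $x^*\G\cong h^*\G$ that is the identity at both ends. For $j\leq b$ we have $h(y_j)=\epsilon_j(z)(y_j^\flat)^\natural$, with $\epsilon_j(z)$ a unit. Hence $h^{-1}(U)=x^{-1}(U)$. This proves the claim if $\F$ is constant.

In general, consider the smooth $K$-scheme
\[
X'=\Spec A_K[w_j,\epsilon_j^{\pm1}:j\leq b]/(\epsilon_jw_j^q-y_j).
\]
By Abhyankar's lemma and purity, the pullback of $V$ extends to a torsor $V'$ on all of $X'$. Lift $x$ and $h$ to $X'$ by taking, respectively,
\[
(w_j,\epsilon_j)=\bigl(((y_j^\flat)^{1/q})^\sharp,\ 1\bigr),\qquad
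(w_j,\epsilon_j)=\bigl(((y_j^\flat)^{1/q})^\natural,\ \epsilon_j(z)\bigr).
\]
The lifts agree at both ends. Let $W$ be the space of isomorphisms between the two pullbacks of $V'$. Generic points of $B$ lie over $U$, so Proposition \ref{prop:transport} applies with $r'=r-\delta>t$. This proves the claim.

\emph{Step 4: conclusion.} We can now regard $h^*\omega$ as a class in $H^i(B\times\D',x^*\G)$. By (D3), the $i$-th direct image of $x^*\G$ on $\D'$ is the constant sheaf with value $H^i(B,x^*\G)$. Since $\D'$ is connected, the restrictions of $h^*\omega$ to the two ends agree. Thus $\omega_C$ and $\sigma\omega_C$ have the same image in $H^i(B,x^*\G)$.

The $p$-group $\mu_{p^l}(C)^N$ acts transitively on the geometric fibers of $B_l\to\widehat X_C$. Averaging over it shows that pullback to $B_l$ is injective on cohomology. By (D2) the same holds for $B$. Hence $\omega_C=\sigma\omega_C$.
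\end{proof}

\subsection{Models with normal crossings}\label{ss:log}

Let $(X,D)$ be as in Theorem \ref{thm:log}. We may assume that $X$ has pure relative dimension $d$. Let $\mathcal J$ be the $d$-th Fitting ideal of the sheaf of relative logarithmic differentials of $(X,D)$ over $(\Spec\OO_K,\Spec k)$. At a generic point of the special fiber with local field $M$, its valuation is the number $\delta_\tor(M/K)$ of \eqref{eq:leal}.

\begin{definition}
The number $\delta_\tor(X,D)$ is the infimum of the rational $a\geq0$ such that, locally on $X$, there is an effective divisor $Z\leq a\operatorname{div}(\pi)$ with $\OO_X(-Z)\subset\mathcal J$.
\end{definition}

If $(X,D)$ is log smooth, for instance semistable, then $\mathcal J=\OO_X$ and $\delta_\tor(X,D)=0$.

\begin{proof}[Proof of Theorem \ref{thm:log}]
We apply Theorem \ref{thm:main} to tame covers of growing degree. We may assume that $k$ is algebraically closed, and work \'etale locally at a closed point of the special fiber. Fix a rational $a>\delta_\tor(X,D)$.

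Choose parameters $x_1,\dots,x_{d+1}$ such that $D$ is given by $x_1\cdots x_s=0$. They embed $X$ in a scheme $Q$ that is \'etale over $\mathbb A^{d+1}_{\OO_K}$, as the hypersurface
\[
f=\pi,\qquad f=w\prod_{l\leq s}x_l^{m_l},
\]
where $w$ is a unit. The horizontal components of $D$ are those with $m_l=0$. The ideal $\mathcal J$ is generated by the $\theta(f)/f$, where $\theta$ runs over the vector fields on $Q$ that are logarithmic along $x_1\cdots x_s=0$.

Let $N$ be prime to $p$ and to the order of $\F$. Put
\[
K_N=K(\pi^{1/N}),\qquad Q_N=Q[w^{1/N},x_1^{1/N},\dots,x_s^{1/N}],\qquad X_N=X\times_QQ_N.
\]
Then $X_N$ is regular. It is the hypersurface $f^{1/N}=\pi^{1/N}$ in the smooth scheme $Q_N\otimes\OO_{K_N}$. Let $H_N$ consist of the divisors $x_l^{1/N}=0$ with $l\leq s$ and $m_l=0$.

Each $\theta$ as above lifts to $Q_N$, and
\[
\theta(f^{1/N})=N^{-1}f^{1/N}\,\theta(f)/f.
\]
Moreover $(\pi^{1/N})^{\lceil Na\rceil}\in\mathcal J\OO_{X_N}$. By Lemma \ref{lem:different}(ii), the different of $(X_N,H_N)$ over $K_N$ is at most $Na+2$. By (R3), the pullback of $\F$ has conductor at most $Nt+1$ over $K_N$. Also $e_{K_N}=Ne_K$.

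By Theorem \ref{thm:main}, the group $G_{K_N}^{(u')}$ acts trivially on the nearby cycles on $X_N$ for $u'>N\varphi_a(t)+4$. The map $X_N\to X\otimes\OO_{K_N}$ is finite, and is \'etale of degree $N^s$ over $U$. So $R\Psi(j_!\F)$ is a direct summand of the direct image of those nearby cycles. Since $G_K^u=G_{K_N}^{(Nu+1)}$, the group $G_K^u$ acts trivially for $u>\varphi_a(t)+3/N$. Let $N$ tend to infinity and $a$ to $\delta_\tor(X,D)$.
\end{proof}

\section{Sheaves of $p$-power order}

In this section $K$ has characteristic zero. Step 4 above fails for $p$-torsion sheaves, and so does the passage from local to global statements. We therefore glue the local homotopies. The space of all choices involved is a family of polydiscs, whose cohomology can be killed by shrinking them.

\begin{lemma}\label{lem:polydisc}
Let $\Omega$ be a complete algebraically closed extension of $K$. Let $\mathbb B(a)$ be the polydisc $v(y_1),\dots,v(y_m)\geq a$ over $\Omega$. If $q\geq1$ and $a>e'/q$, then the restriction
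\[
H^q(\mathbb B(0),\Z/p)\to H^q(\mathbb B(a),\Z/p)
\]
is zero.
\end{lemma}

\begin{proof}
Choose $\gamma\in\Omega$ with $e'/q<v(\gamma)<a$, and identify $\Z/p$ with $\mu_p$. Let $\mathcal R$ and $\mathcal R'$ be the strict henselizations of $\OO_\Omega[y]$ and $\OO_\Omega[y/\gamma]$ at the origins of their special fibers. A strictly smaller polydisc lifts to every \'etale neighborhood of the origin. So the restriction factors as
\[
H^q(\mathbb B(0))\to H^q(\mathcal R[1/p])\to H^q(\mathcal R'[1/p])\to H^q(\mathbb B(a)).
\]

By \cite[Theorem 10.1]{BMS} and \cite[Theorem 1.8]{BM}, the second group is generated by symbols $\{f_1,\dots,f_q\}$ with $f_l\in\mathcal R^\times$. Constants are $p$-th powers, so we may assume that $f_l(0)=1$. The $f_l$ then map into $1+\gamma\mathcal R'$. Since the residue field is infinite, this group is generated by the elements $1+x$ with $x\in\gamma\mathcal R'^\times$.

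For such an $x$, and for $x'\in\gamma^l\mathcal R'$ with $l\geq1$, the Steinberg relations for $-x$ and $-x(1+x')$ give
\[
\{1+x,\ 1+x'\}=-\Bigl\{1+\frac{xx'}{1+x},\ -x(1+x')\Bigr\},
\]
as in \cite[Lemma 4.1]{BK}. By induction, each of our symbols becomes a sum of symbols with an entry in $1+\gamma^q\mathcal R'$. Such an entry is a $p$-th power by Hensel's lemma, because $qv(\gamma)>e'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:p}]
We may assume that $X$ is connected. By (R4) we may then assume that $k$ is algebraically closed, retaining the flat map to the original model. Let $V$ be the monodromy torsor of $\F$. Until the last step we assume that $n=1$.

Choose rational numbers $0=b_0<\dots<b_i<c$ and $r<u$ such that
\[
b_q-b_{q-1}>\frac{e'}q,\qquad r':=r-\delta-2c>\max\Bigl\{t,\frac{e_K}{p-1}\Bigr\}.
\]
The hypothesis on $u$ allows this. Let $\omega\in H^i(X_L,\F)$ with $L/K$ finite Galois, let $1\neq\sigma\in G(L/K)^{(u)}$, and apply Proposition \ref{prop:disc}. We must show that $\omega_C=\sigma\omega_C$.

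\emph{Step 1: the space of choices.} Embed $X$ in $\mathbb P^N$, and let $P_0,\dots,P_N$ be the standard charts. For a nonempty set $\Sigma$ of indices, put $P_\Sigma=\bigcap_{\alpha\in\Sigma}P_\alpha$ and $X_\Sigma=X\cap P_\Sigma$. By Lemma \ref{lem:different}, each $P_\alpha$ carries an Euler derivation $\partial_\alpha$ of level $\delta$.

For $0\leq b\leq c$, let $Z_b$ be the sheaf over $\widehat X_C\times\D$ whose points above $(x,\eta)$ are the following data over the untilt $\natural$:
\begin{itemize}
\item a point $z$ of $\mathbb P^N$ with $z\equiv\kappa(x)\pmod{\pi^{r-b}}$, locally in the standard charts;
\item elements $\lambda_0,\dots,\lambda_N\in\pi^{-b}R^{\natural+}$ with sum $1$, such that $\lambda_\alpha$ vanishes at every point where $x\notin\widehat X_{\alpha,C}$.
\end{itemize}
Let $Z_{b,\Sigma}$ be the part where $x\in\widehat X_{\Sigma,C}$ and $\lambda_\alpha=0$ for all $\alpha\notin\Sigma$. It is a family of closed polydiscs over $\widehat X_{\Sigma,C}\times\D$. The finitely many $Z_{b,\Sigma}$ form a v-cover of $Z_b$. By (D4), $Z_b$ is a spatial diamond.

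On $Z_{c,\Sigma}$, apply Lemma \ref{lem:hensel}(a) to the point $z$, with
\[
P=\OO(P_\Sigma)\otimes R^{\natural+},\qquad \partial/a=\pi^{-\delta}\sum_{\alpha\in\Sigma}\lambda_\alpha\partial_\alpha.
\]
Here $d=\delta+c$, and the precision of $z$ is $r-c$. The points $\rho(z)$ agree on the overlaps, since the derivations do. They glue to a morphism
\[
h:Z_c\to\widehat X_L,\qquad h\equiv\kappa\circ x\pmod{\pi^{r'}}.
\]
Let $Z'_b\subset Z_b$ be the locus where $\eta\in\{0,\eta_\sigma\}$ and $z=x$. On $Z_b'$ we have $h=x$ as maps to $\widehat X_K$.

\emph{Step 2: the coefficients.} Let $b<c$. We claim that $W=\Isom(x^*V,h^*V)$ has a section on $Z_b|_{\D'}$ that is the identity on $Z'_b$. This is clear if $\F$ is constant. Otherwise we use repeatedly that two sections of $W$ agree on an open and closed set.

Fix $\Sigma$ and $\alpha\in\Sigma$. Form the space $B$ of \S\ref{ss:transport} for $X_\Sigma$, using generators that include the coordinates $y$ of $P_\alpha$. Choose $\gamma_s\in C^\flat$ of valuation $s$. The formulas
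\[
z=(y^\flat)^\natural+(\gamma_{r-c}\,\zeta)^\natural,\qquad
\lambda_\beta=(\gamma_{-c}\,\zeta'_\beta)^\natural\quad(\beta\in\Sigma\setminus\{\alpha\})
\]
define a map $B\times\D^m\to Z_{c,\Sigma}$, where $\D^m$ has coordinates $(\eta,\zeta,\zeta')$. The preimage $T$ of $Z_{b,\Sigma}|_{\D'}$ is the product of $B$ with a strictly smaller polydisc. By Proposition \ref{prop:transport}, $W$ has a section on $T$ that is the identity at $o$ and $o_\sigma$.

This section descends along the v-cover $T\to Z_{b,\Sigma}|_{\D'}\times_{\widehat X_{\Sigma,C}}B$. Indeed, over a geometric point of $B\times\D'$, two points with the same image differ by multiplying their coordinates by elements of $\Z_p(1)$. So the fiber of the self-product of this cover is a union of polydiscs through the origin, and at the origin the two pullbacks agree.

The map $Z_{b,\Sigma}|_{\D'}\to\widehat X_{\Sigma,C}$ has connected geometric fibers. Hence, after any base change, a section of $W$ is determined by its values at $o$. It follows that our section descends further to $Z_{b,\Sigma}|_{\D'}$. It is the identity on all of $Z'_b\cap Z_{b,\Sigma}$, since the polydiscs in which $\lambda$ varies are connected. The overlaps $Z_{b,\Sigma}\cap Z_{b,\Sigma'}$ also have connected fibers, and the two sections agree on their intersection with $Z'_b$. So the sections glue, which proves the claim.

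\emph{Step 3: descent of the class.} Put
\[
Y=\widehat X_C\times\D',\qquad Y'=\widehat X_C\times\{0,\eta_\sigma\},
\]
and restrict all the $Z_b$ to $Y$. We show that $\omega'=(\omega_C,\sigma\omega_C)\in H^i(Y',\F)$ extends to $Y$. The obstruction is a class $\mathrm{ob}\in H^{i+1}(Y,\G)$, where $\G$ is the extension by zero of $\F|_{Y\setminus Y'}$.

Let $f_b:Z_b\to Y$ and $f_b':Z_b'\to Y$ be the projections, and put
\[
\KK_b=\operatorname{fib}\bigl(Rf_{b*}x^*\F\to Rf'_{b*}x^*\F\bigr).
\]
By (D3), the stalk of $\KK_b$ at $\Spa(\Omega,\Omega^+)$ is the cohomology of the fiber of $Z_b$ relative to the fiber of $Z_b'$. We may replace $\Omega^+$ by $\OO_\Omega$. Indeed, the inclusion of the smaller fiber pulls back, over each geometric point of the larger one, to a nonempty strictly local space. So its derived direct image leaves constant sheaves unchanged.

The fiber of $Z_b$ over $\Spa(\Omega,\OO_\Omega)$ is a polydisc over $\Omega^\natural$, whose radii are all proportional to $|\pi|^{-b}$. The fiber of $Z'_b$ is either empty or a retract of it. So $\mathcal H^0(\KK_b)=\G$, and the stalks of $\mathcal H^q(\KK_b)$ embed in the cohomology of these polydiscs. By Lemma \ref{lem:polydisc},
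\begin{equation}\label{eq:zero}
\mathcal H^q(\KK_{b_q})\to\mathcal H^q(\KK_{b_{q-1}})\quad\text{is zero for }1\leq q\leq i.
\end{equation}

By Step 2, the class $h^*\omega$ extends the pullback of $\omega'$ from $Z'_{b_i}$ to $Z_{b_i}$. Hence $\mathrm{ob}$ vanishes in $H^{i+1}(Y,\KK_{b_i})$, and is the boundary of a class in $H^i(Y,\tau_{\geq1}\KK_{b_i})$. That class comes from $\tau_{[1,i]}\KK_{b_i}$. By \eqref{eq:zero}, a class that comes from $\tau_{[1,q]}\KK_{b_q}$ restricts to one that comes from $\tau_{[1,q-1]}\KK_{b_{q-1}}$. After $i$ steps our class restricts to zero. The restrictions are the identity on $\G$, so $\mathrm{ob}=0$.

\emph{Step 4: constancy.} Through the standard untilt, $Y$ is a limit of products of $\widehat X_C$ with rigid discs over $C$. By (D2), the extension of $\omega'$ comes from one of these products. Since $X$ is proper, the comparison theorem and proper base change show that the $i$-th direct image of $\F$ on the disc is constant. Therefore $\omega_C=\sigma\omega_C$. This proves the theorem for $n=1$.

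\emph{Step 5: arbitrary $n$.} Let $M^a$ be the image of $H^i(X_{\overline K},p^a\F)$ in $H^i(X_{\overline K},\F)$. For $l\geq1$, put
\[
N_l=\{g\in G_K:(g-1)M^a\subset M^{a+l}\text{ for all }a\},\qquad
u_l=t+\delta+e'\Bigl(l+2\sum_{q=1}^i\frac1q\Bigr).
\]
The $N_l$ are open normal subgroups, the quotients $N_l/N_{l+1}$ are elementary abelian $p$-groups, and $N_n$ acts trivially. We show by induction that $G_K^{(u)}\subset N_l$ for $u>u_l$. The case $l=1$ follows from what we have proved, applied to the sheaves $p^a\F/p^{a+1}\F$.

Assume the statement for $l$, and let $L_l$ be the fixed field of $N_l$. The function $\psi_{L_l/K}$ has slope $[L_l:K]$ beyond $u_l-1$, and $u_l-1>0$. So for $u>u_l+e'$ we have $G_K^{(u)}=G_{L_l}^{w}$ with $w>pe_{L_l}/(p-1)$. A cyclic extension of $L_l$ of degree $p$ has break at most $pe_{L_l}/(p-1)$ \cite[Chapter IV, \S2, Exercise 3]{Se}. Hence $G_K^{(u)}\subset N_{l+1}$.
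\end{proof}

\section{The bound in basic cases}

\subsection{Finite extensions}\label{ss:sharp}

\begin{proposition}
Assume that $k$ is perfect, and let $\delta\geq1$ be an integer. There is a finite separable extension $L/K$ with $\delta(\Spec\OO_L)=\delta$ and with the following property. For every nonzero lisse sheaf $\F$ on $\Spec L$ with conductor exactly $t$, the last break of $H^0((\Spec L)_{\overline K},\F)$ for the filtration $G_K^{(u)}$ is $\varphi_\delta(t)$.
\end{proposition}

\begin{proof}
If $\delta\leq e_K$, take $g=y^p-\pi^\delta y-\pi$. Otherwise write $\delta=\delta_0+me_K$ with $1\leq\delta_0\leq e_K$, and take
\[
g=z^p-\pi^{\delta_0}z-\pi,\qquad z=(1+y)^{p^m}-1.
\]
In both cases $g$ is Eisenstein, and $v(g'(y))=\delta$ at a root $y$. Put $L=K(y)$. Then $\delta(\Spec\OO_L)=\delta$ by Lemma \ref{lem:different}(ii).

By (R2), the last break of the action on the roots is $\delta+\max_{y'\neq y}v(y-y')$. In the first case, the Newton polygon of $g(y+T)$ gives $v(y-y')=\delta/(p-1)$. In the second, the root $y'=\zeta_p(1+y)-1$ gives $v(y-y')=e_K/(p-1)$, and no root is closer by Theorem \ref{thm:main}. So this break is $\varphi_\delta(0)$.

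For $u\leq\varphi_\delta(0)$, the group $G_K^{(u)}$ permutes the summands of the induced representation nontrivially. For larger $u$, Herbrand's theorem gives $G_K^{(u)}=G_L^{([L:K](u-\delta))}$. The proposition follows.
\end{proof}

Taking products with projective spaces, we see that Theorem \ref{thm:main} is optimal in every dimension. The same examples show that the coefficients of $t$ and $\delta$ in Theorem \ref{thm:p} are optimal.

\subsection{Torsors under finite flat group schemes}

Assume that $K$ has characteristic zero. Let $\mathcal N$ be a finite flat commutative group scheme over $\OO_K$ killed by $p^m$, with $m\geq1$. Let $X\to Y$ be an $\mathcal N$-torsor over a smooth $\OO_K$-scheme.

The complex $L_{X/Y}$ is the derived pullback of the module of invariant differentials of $\mathcal N$ \cite[Chapter VII]{Il}, so it is killed by $p^m$. Since $Y$ is smooth, $\Ext^1(L_{X/\OO_K},-)$ is locally a quotient of $\Ext^1(L_{X/Y},-)$. Thus $\delta(X)\leq me_K$. By Theorem \ref{thm:main}, for every prime $\ell\neq p$, the group $G_K^{(u)}$ acts trivially on all $R^i\Psi(\Z/\ell^s)$ for
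\[
u>e_K\Bigl(m+\frac1{p-1}\Bigr).
\]
For $X=\mathcal N$ and $Y=\Spec\OO_K$, this is Fontaine's theorem \cite[Th\'eor\`eme A]{Fo}. So his bound holds, with the same constant, in every dimension and every cohomological degree.

\end{document}
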